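\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newcommand{\ip}[1]{\mathopen{\langle}#1\mathclose{\rangle}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Thmint}{Theorem}
\renewcommand{\theThmint}{\Alph{Thmint}}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rc}{\rtimes_{\mathrm r}}
\newcommand{\rca}[1]{\rtimes_{{\mathrm r}, #1}}
\newcommand{\rg}{\mathrm{C}^\ast_{\mathrm r}}
\newcommand{\Int}[2]{{\rm Int}(#1 \subset #2)}
\newcommand{\E}{{\mathbf E}}
\newcommand{\IB}{\mathbb B}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\IM}{\mathbb M}
\newcommand{\IN}{\mathbb N}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
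\newcommand{\cS}{\mathcal S}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fH}{\mathfrak H}
\newcommand{\cspan}{\mathop{\overline{\rm span}}}
\DeclareMathOperator{\SL}{SL}

\title[Splitting beyond the approximation property]{Crossed product splitting of intermediate \Cs-algebras beyond the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B\subset A$ be a \Cs-irreducible, centrally $\Gamma$-free inclusion of unital $\Gamma$-\Cs-algebras. Suzuki proved that if $\Gamma$ has the approximation property (AP), then every intermediate \Cs-algebra of $B\subset A\rc\Gamma$ becomes a twisted crossed product after tensoring with $\cO_2$. We show that this conclusion holds for all such inclusions if and only if $\rg(\Gamma)$ has Wassermann's slice map property S, and that this condition is strictly weaker than the AP.

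For the latter, we prove that a group acting on a finite dimensional CAT(0) cube complex satisfies the condition as soon as the vertex stabilizers do. We then construct a finitely generated group without the AP which acts freely on a CAT(0) square complex. This answers the existence part of a question of Suzuki, and gives a \Cs-algebra with property S but without the operator approximation property.

For an arbitrary exact group, we show that all nuclear intermediate \Cs-algebras split. Whether the non-nuclear ones always do remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
One way to understand an inclusion of operator algebras is to list the algebras lying in between. For inclusions built from a group action there is an evident supply of them, coming from subgroups and invariant subalgebras. The problem is to show that no others appear in the completion. Let us recall three answers for reduced crossed products by a discrete group $\Gamma$.

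\noindent
(1) {\bf Varying the group.} For an outer action on a unital simple \Cs-algebra $A$, the intermediate \Cs-algebras of $A\subset A\rc\Gamma$ correspond to the subgroups of $\Gamma$ (Cameron--Smith \cite{CS}; see \cite{KM} for Fell bundles). Kennedy--Ursu \cite{KU} treat non-simple $A$ when $\Gamma$ has the approximation property (AP) of Haagerup--Kraus \cite{HK}.\\
(2) {\bf Varying the coefficients.} When $\Gamma$ has the AP and $B\subset A$ is centrally $\Gamma$-free, the intermediate \Cs-algebras of $B\rc\Gamma\subset A\rc\Gamma$ are crossed products (Suzuki \cite{SuzCMP}; see \cite{AHS} for other freeness conditions).\\
(3) {\bf Varying both.} When $\Gamma$ has the AP and $B\subset A$ is centrally $\Gamma$-free and \Cs-irreducible, the intermediate \Cs-algebras of $B\subset A\rc\Gamma$ are twisted crossed products after tensoring with $\cO_2$ (Suzuki \cite{Suz24}).

The AP enters these results at a single step, where an element of the crossed product is recovered from its Fourier coefficients. If the coefficients range over an arbitrary closed subspace, this step is equivalent to the AP (\cite{Suz17}, Proposition 3.4; see also \cite{CN}). For \Cs-subalgebras it fails for non-exact groups, and the remaining groups were left open in \cite{SuzCMP}, Remark 3.5. After Lemma 2.2 of \cite{Suz24}, Suzuki asks whether it can hold for some, or for all, exact groups without the AP. A special case, the invariant translation approximation property, is an obstacle in the recent work of Houdayer--Le Bars \cite{HL} on lattices.

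In this article we determine the groups for which (3) holds, and we show that they go beyond the AP. The terminology is explained in Section \ref{section:Prelim}.

\begin{Thmint}\label{Thmint:main}
For a discrete group $\Gamma$, the following are equivalent.
\begin{enumerate}[\upshape(1)]
\item $\rg(\Gamma)$ has Wassermann's property {\rm S}.
\item Let $B\subset(A,\alpha)$ be any \Cs-irreducible, centrally $\Gamma$-free inclusion of unital $\Gamma$-\Cs-algebras, and let $C\in\Int{B}{A\rca{\alpha}\Gamma}$. Then there are a subgroup $\Lambda<\Gamma$ and an $(\cO_2\otimes(C\cap A),\Lambda)$-respecting map $\fu$ with
\[\cO_2\otimes C=(\cO_2\otimes(C\cap A))\rca{{}^\fu\alpha,{\rm d}\fu}\Lambda.\]
\item Every inclusion $D\subset A$ of $\Gamma$-\Cs-algebras satisfies
\[D\rc\Gamma=\{x\in A\rc\Gamma:\E_s(x)\in D\text{ for all }s\in\Gamma\}.\]
\end{enumerate}
\end{Thmint}
The proof is given in Section \ref{section:proof}. We write $\cS$ for the class of these groups. It contains the groups with the AP and consists of exact groups. The next two theorems are the main part of the article. Together they show that Theorem \ref{Thmint:main} is a proper extension of the main theorem of \cite{Suz24}.

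\begin{Thmint}\label{Thmint:cube}
Let $\Gamma$ act on a finite dimensional ${\rm CAT}(0)$ cube complex. Then $\Gamma\in\cS$ if and only if all vertex stabilizers belong to $\cS$.
\end{Thmint}
The complex need not be locally finite, and the action need not be proper. In particular $\cS$ is closed under arbitrary amalgamated free products and HNN extensions. It is also closed under subgroups, extensions and directed unions (Proposition \ref{Prop:perm}). For exactness, the analogue of Theorem \ref{Thmint:cube} is due to Guentner--Niblo \cite{GN}. For the AP, the analogue is false, even with trivial stabilizers.

\begin{Thmint}\label{Thmint:example}
There is a finitely generated torsion-free group $\Gamma$ which acts freely on a two dimensional ${\rm CAT}(0)$ cube complex and does not have the AP. Consequently all statements in Theorem \ref{Thmint:main} hold for $\Gamma$, while $\rg(\Gamma)$ fails the operator approximation property.
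\end{Thmint}
Thus the ``some'' part of Suzuki's question has an affirmative answer. It also follows that the slice map property for \Cs-subalgebras \cite{Was} is strictly weaker than the one for closed subspaces \cite{Kra}, and that the invariant translation approximation property does not imply the AP. We know of no earlier example for any of these statements. Theorem \ref{Thmint:example} should be compared with the theorem of Guentner--Higson \cite{GH} and Mizuta \cite{Miz}, by which a \emph{metrically proper} action on such a complex forces weak amenability.

Since finitely supported multipliers are not available, the proof of Theorem \ref{Thmint:cube} has to use self-adjointness. We do so through the bicommutant theorem. In Section \ref{section:comm} we prove a commutation theorem for representations induced from subgroups in $\cS$. It extends the von Neumann algebraic reconstruction in \cite{Suz24}, Lemma 7.6. In Section \ref{section:cube} we show that, after cutting by a sphere of the complex, \emph{every} bounded functional comes from such a representation. The geometric input is a form of Mizuta's inclusion--exclusion formula \cite{Miz}. The group in Theorem \ref{Thmint:example} is built in Section \ref{section:example}. Its relations are designed to reproduce the mechanism by which Lafforgue--de la Salle \cite{LS} disproved the AP for $\SL(3,\IZ)$.

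We do not settle the ``all'' part of the question. In particular, we do not know whether $\SL(3,\IZ)\in\cS$. For general exact groups we prove the following in Section \ref{section:exact}.
\begin{Thmint}\label{Thmint:exact}
Let $\Gamma$ be exact, and let $B\subset(A,\alpha)$ be as in Theorem \ref{Thmint:main} $(2)$. Then the conclusion there holds for every $C\in\Int{B}{A\rca{\alpha}\Gamma}$ with property {\rm S}, and in particular for every nuclear $C$.
\end{Thmint}

\section{Preliminaries}\label{section:Prelim}
\subsection{Notations}
\begin{itemize}
\item All groups are discrete, and $e$ denotes the unit. The left regular representation is denoted by $\lambda$.
\item The symbol `$\otimes$' stands for the minimal tensor product. In $A\otimes\rg(\Gamma)$ we abbreviate $1\otimes\lambda_s$ to $\lambda_s$.
\item $\Int{B}{A}$ is the set of \Cs-algebras $C$ with $B\subset C\subset A$.
\item $\E_s\colon A\rc\Gamma\to A$ is the coefficient map at $s\in\Gamma$, so that $\E_s(at)=\delta_{s,t}a$. We use it also on $A\otimes\rg(\Gamma)$, the crossed product of the trivial action.
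\item For $L<\Gamma$, $\Phi_L\colon A\otimes\rg(\Gamma)\to A\otimes\rg(L)$ is the canonical conditional expectation.
\end{itemize}

\subsection{Inclusions and splitting}
Let $B\subset(A,\alpha)$ be a unital inclusion of $\Gamma$-\Cs-algebras. It is \emph{\Cs-irreducible} \cite{Ror} if every member of $\Int{B}{A}$ is simple. It is \emph{centrally $\Gamma$-free} \cite{SuzCMP} if for all $s\neq e$, $a,b\in A$ and $\epsilon>0$, there is a sequence $(\xi_n)_n$ in $B$ such that $\sum_n\xi_n^\ast\xi_n$ converges to a contraction and
\[\Big\|\sum_n\xi_n^\ast a\xi_n-a\Big\|<\epsilon,\qquad\Big\|\sum_n\xi_n^\ast b\alpha_s(\xi_n)\Big\|<\epsilon.\]
We use central freeness only through the next result, which holds for every group.
\begin{Lem}[\cite{Suz24}, Lemma 3.1]\label{Lem:cf}
If $B\subset(A,\alpha)$ is centrally $\Gamma$-free, then $\E_s(C)s\subset C$ for all $C\in\Int{B}{A\rca{\alpha}\Gamma}$ and $s\in\Gamma$.
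\end{Lem}

Let $1\in D\subset A$ and $\Lambda<\Gamma$. A map $\fu$ from $\Lambda$ to the unitary group of $A$ is \emph{$(D,\Lambda)$-respecting} if
\[\fu_s\alpha_s(D)\fu_s^\ast=D,\qquad{\rm d}\fu_{s,t}:=\fu_s\alpha_s(\fu_t)\fu_{st}^\ast\in D\qquad(s,t\in\Lambda).\]
Then ${}^\fu\alpha_s:={\rm Ad}(\fu_s)\circ\alpha_s$ and ${\rm d}\fu$ form a cocycle action on $D$. Its reduced crossed product is canonically identified with
\[D\rca{{}^\fu\alpha,{\rm d}\fu}\Lambda=\cspan\{d\fu_ss:d\in D,\ s\in\Lambda\}\subset A\rca{\alpha}\Gamma;\]
see \cite{Suz24}, Section 2.5. We say that $C\in\Int{B}{A\rca{\alpha}\Gamma}$ \emph{splits} if it satisfies the conclusion of Theorem \ref{Thmint:main} (2). There $\Gamma$ acts trivially on $\cO_2$.

\subsection{The AP and property S}
A function $\varphi\colon\Gamma\to\IC$ is a \emph{Herz--Schur multiplier} if there are bounded families of vectors in a Hilbert space with $\varphi(gh^{-1})=\ip{\xi_h,\eta_g}$ for $g,h\in\Gamma$. The infimum of $\sup\|\xi_h\|\sup\|\eta_g\|$ is denoted by $\|\varphi\|_{\rm cb}$. On every reduced crossed product, $as\mapsto\varphi(s)as$ extends to a map $m_\varphi$ of norm at most $\|\varphi\|_{\rm cb}$. The space of multipliers is the dual of the completion $Q(\Gamma)$ of $\ell^1(\Gamma)$ in the norm
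\[\|\mu\|_Q:=\sup\Big\{\Big|\sum_s\mu(s)\varphi(s)\Big|:\|\varphi\|_{\rm cb}\leq1\Big\}.\]
The group has the \emph{AP} if $1$ lies in the weak-$\ast$ closure of the finitely supported functions. By \cite{HK}, this holds if and only if there are finitely supported $\varphi_i$ with $m_{\varphi_i}\to\id$ pointwise on $A\otimes\rg(\Gamma)$ for every $A$, and if and only if $\rg(\Gamma)$ has the operator approximation property. See also \cite{BO}, Section 12.4.

\begin{Def}[Wassermann \cite{Was}]
A \Cs-algebra $P$ has \emph{property {\rm S}} if every inclusion $D\subset A$ of \Cs-algebras satisfies
\[D\otimes P=\{y\in A\otimes P:(\id\otimes\omega)(y)\in D\text{ for all }\omega\in P^\ast\}.\]
\end{Def}
Nuclear \Cs-algebras have property S. Taking for $D$ an ideal, one sees that property S implies exactness.

The condition on $y$ above says that $(\psi\otimes\id)(y)=0$ for all $\psi\in A^\ast$ vanishing on $D$. An element of $\rg(\Gamma)$ is determined by its coefficients. Hence for $P=\rg(\Gamma)$ the right hand side equals
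\[F_\Gamma(D):=\{y\in A\otimes\rg(\Gamma):\E_s(y)\in D\text{ for all }s\in\Gamma\}.\]
We write $\Gamma\in\cS$ if $\rg(\Gamma)$ has property S, that is, if $F_\Gamma(D)=D\otimes\rg(\Gamma)$ for all $D\subset A$. Clearly the AP implies $\Gamma\in\cS$. It suffices to test unital inclusions $1\in D\subset A$, as one sees by adjoining a unit and applying the resulting character.

\section{Proof of Theorem \ref{Thmint:main}}\label{section:proof}
We first pass from tensor products to graded algebras. This is the usual application of Fell's absorption principle (cf.~\cite{HK}, \cite{Suz17}).

Let $\fA\subset\IB(\fH)$ be a \Cs-algebra, and let $(p_g)_{g\in\Gamma}$ be mutually orthogonal projections on $\fH$ with sum $1$. Put
\[\fA_s:=\{a\in\fA:ap_g=p_{sg}a\text{ for all }g\in\Gamma\},\]
and assume that these spaces span a dense subspace of $\fA$. Then $x^{(s)}:=\sum_gp_{sg}xp_g$ defines a contractive projection of $\fA$ onto $\fA_s$. The basic example is a regular representation of a reduced (twisted) crossed product, where $x^{(s)}=\E_s(x)s$.

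Consider the unitary $W:=\sum_gp_g\otimes\lambda_g$ and the isometry $U\xi:=\sum_gp_g\xi\otimes\delta_g$. We have $W(a\otimes1)W^\ast=a\otimes\lambda_s$ for $a\in\fA_s$, and $U^\ast(x\otimes\lambda_s)U=x^{(s)}$ for $x\in\fA$. We thus obtain contractions
\[\delta\colon\fA\to\fA\otimes\rg(\Gamma),\qquad\Delta\colon\fA\otimes\rg(\Gamma)\to\fA\]
satisfying
\begin{equation}\label{eq:Fell}
\E_s(\delta(x))=x^{(s)},\qquad\Delta(x\otimes\lambda_s)=x^{(s)},\qquad\Delta\circ\delta=\id.
\end{equation}

\begin{Lem}\label{Lem:rec}
Assume $\Gamma\in\cS$. Let $\fD\subset\fA$ be a \Cs-subalgebra invariant under all the maps $x\mapsto x^{(s)}$. If $x\in\fA$ satisfies $x^{(s)}\in\fD$ for all $s$, then $x\in\cspan\bigcup_s(\fD\cap\fA_s)$.
\end{Lem}
\begin{proof}
By \eqref{eq:Fell}, we have $\delta(x)\in F_\Gamma(\fD)=\fD\otimes\rg(\Gamma)$. Now apply $\Delta$.
\end{proof}

The next lemma isolates the part of Suzuki's argument that does not depend on the group (cf.~\cite{Suz24}, Lemma 3.3). We include the proof for completeness.
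\begin{Lem}\label{Lem:split}
Let $B\subset(A,\alpha)$ be a unital \Cs-irreducible inclusion. Then $C\in\Int{B}{A\rca{\alpha}\Gamma}$ splits if and only if $C=\cspan\bigcup_s(C\cap As)$.
\end{Lem}
\begin{proof}
Necessity follows by slicing with a state on $\cO_2$. For the converse, put
\[X_s:=\cO_2\otimes\{a\in A:as\in C\},\qquad D:=X_e=\cO_2\otimes(C\cap A),\]
and write $\alpha$ for $\id\otimes\alpha$. Then
\[X_s\alpha_s(X_t)\subset X_{st},\quad X_s^\ast=\alpha_s(X_{s^{-1}}),\quad X_sX_s^\ast\subset D,\quad X_s^\ast X_s\subset\alpha_s(D).\]
As $C\cap A$ is simple, $D$ is purely infinite simple with ${\rm K}_0(D)=0$. Hence all its nonzero projections are equivalent (see \cite{Cun}, \cite{Rorbook}).

Let $\Lambda:=\{s:X_s\neq\{0\}\}$, and take $s\in\Lambda$ and $0\neq x\in X_s$. Choose $d\in D$ with $dxx^\ast d^\ast=1$. Then $x^\ast d^\ast dx$ is a nonzero projection in $\alpha_s(D)$, so it is the range projection of an isometry $w\in\alpha_s(D)$. The element $\fu_s:=dxw\in X_s$ is unitary. We take $\fu_e=1$. Since $X_s\fu_s^\ast\subset D$, we get $X_s=D\fu_s$. The displayed relations now show that $\Lambda$ is a subgroup and that $\fu$ is $(D,\Lambda)$-respecting. By assumption, $\cO_2\otimes C$ is the closed span of the spaces $D\fu_ss$.
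\end{proof}

For the necessity of property S, we place an arbitrary inclusion inside a \Cs-irreducible, centrally free one, by a Goodearl type inductive limit.
\begin{Lem}\label{Lem:embed}
Let $1\in D_0\subset A_0$ be \Cs-algebras with the trivial $\Gamma$-action. Then there are a \Cs-irreducible, centrally $\Gamma$-free inclusion $B\subset(A,\alpha)$, a unital equivariant embedding $A_0\subset A$ with $D_0\subset B$, and an equivariant conditional expectation $A\to A_0$ which maps $B$ into $D_0$.
\end{Lem}
\begin{proof}
Every unital \Cs-algebra embeds unitally in a simple one: represent it with sufficiently large infinite multiplicity, and divide $\IB(\fH)$ by its maximal ideal. Given $D_k\subset A_k$, choose such an embedding $\pi_k\colon A_k\to Z_k$ and put
\[A_{k+1}:=\IM_2\otimes A_k\otimes Z_k,\qquad D_{k+1}:=\IM_2\otimes D_k\otimes Z_k.\]
We embed $A_k$ in $A_{k+1}$ by
\[a\mapsto e_{11}\otimes a\otimes1+e_{22}\otimes1\otimes\pi_k(a).\]
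This sends $D_k$ into $D_{k+1}$. Taking the $(1,1)$-entry and applying a state on $Z_k$, we get a conditional expectation $A_{k+1}\to A_k$ which maps $D_{k+1}$ into $D_k$. Let $D_\infty\subset A_\infty$ be the inductive limits. The compositions of these expectations define a conditional expectation $\rho\colon A_\infty\to A_0$ with $\rho(D_\infty)\subset D_0$.

Let $P:=\bigotimes_{\Gamma\times\IN}\IM_2$ carry the shift action, and let $\tau$ be its tracial state. Put $A:=P\otimes A_\infty$ and $B:=P\otimes D_\infty$, with the trivial action on $A_\infty$. Then $\tau\otimes\rho$ is the required expectation.

We check \Cs-irreducibility. Let $a\in A$ be positive of norm one. Choose $k$ and a positive $a_0\in P\otimes A_k$ of norm one with $\|a-a_0\|<1/4$. The algebra $R:=P\otimes\IM_2\otimes1\otimes Z_k$ is a simple unital subalgebra of $B$. Since $\id_P\otimes\pi_k$ is injective, $e_{22}a_0e_{22}$ is an element of $R$ of norm one. Hence $b:=(e_{22}a_0e_{22}-1/2)_+\in R$ is nonzero, and $bab\geq b^2/4$. Choose $r_1,\ldots,r_n\in R$ with $\sum_ir_i^\ast b^2r_i=1$. Then $\sum_i(br_i)^\ast a(br_i)\geq1/4$. Thus no member of $\Int{B}{A}$ has a nonzero proper ideal.

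To check central freeness, let $s\neq e$. By approximation, we may assume that $a,b\in(\bigotimes_{\Gamma\times\{1,\ldots,n\}}\IM_2)\otimes A_\infty$. Let $\sigma$ run over the $4^m$ tensor products of the four Pauli matrices (including $1$) placed at the sites $(e,n+1),\ldots,(e,n+m)$. The elements $\xi_\sigma:=2^{-m}\sigma$ commute with $a$ and $b$, and $\sum_\sigma\xi_\sigma^\ast\xi_\sigma=1$. The sum of the tensor squares of the four Pauli matrices is twice the flip. Therefore $\|\sum_\sigma\xi_\sigma^\ast\alpha_s(\xi_\sigma)\|=2^{-m}$, and a large $m$ does the job.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thmint:main}]
The implication (1)$\Rightarrow$(3) is Lemma \ref{Lem:rec} with $\fD=D\rc\Gamma$. Its converse is the case of trivial actions.

(1)$\Rightarrow$(2). By Lemma \ref{Lem:cf}, we may apply Lemma \ref{Lem:rec} to $\fD=C$. Then Lemma \ref{Lem:split} shows that $C$ splits.

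(2)$\Rightarrow$(1). Let $1\in D_0\subset A_0$ and $y\in F_\Gamma(D_0)$. Take $B\subset(A,\alpha)$ as in Lemma \ref{Lem:embed}, and put
\[C:=\{x\in A\rca{\alpha}\Gamma:\E_s(x)\in B\text{ for all }s\in\Gamma\}.\]
This is a \Cs-algebra, because the series $\E_s(xx')=\sum_t\E_t(x)\alpha_t(\E_{t^{-1}s}(x'))$ converges in norm. It contains $B$ and $y$. By (2) and Lemma \ref{Lem:split}, we have $C=B\rca{\alpha}\Gamma$. The equivariant expectation $A\to A_0$ extends to a conditional expectation $A\rca{\alpha}\Gamma\to A_0\otimes\rg(\Gamma)$ acting on coefficients (\cite{BO}, Exercise 4.1.4). The extension fixes $y$ and maps $B\rca{\alpha}\Gamma$ into $D_0\otimes\rg(\Gamma)$. Hence $y\in D_0\otimes\rg(\Gamma)$.
\end{proof}

\begin{Rem}
The twisted and non-unital version of the splitting theorem, \cite{Suz24}, Theorem 4.4, uses the AP only through Lemma 4.2 there. For $\Gamma\in\cS$, the conclusion of that lemma follows from Lemma \ref{Lem:rec}. So that theorem also holds for all $\Gamma\in\cS$. Likewise, Theorem \ref{Thmint:main} (3) replaces the AP in \cite{SuzCMP}, Theorem 2.3. For the inclusion $\IC\subset\ell^\infty(\Gamma)$, statement (3) is the invariant translation approximation property, which Zacharias \cite{Zac} proved under the AP.
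\end{Rem}

\begin{Prop}\label{Prop:perm}
The class $\cS$ is closed under subgroups, directed unions and extensions.
\end{Prop}
\begin{proof}
If $L<\Gamma$ and $\Gamma\in\cS$, then $F_L(D)\subset D\otimes\rg(\Gamma)$. Applying $\Phi_L$ gives $L\in\cS$. If $\Gamma$ is the directed union of subgroups $L_i\in\cS$, then $y\in F_\Gamma(D)$ is the norm limit of $\Phi_{L_i}(y)\in F_{L_i}(D)=D\otimes\rg(L_i)$.

Finally let $N<\Gamma$ be normal with $N,\Gamma/N\in\cS$. The decomposition of $\ell^2(\Gamma)$ into cosets grades $\fA:=A\otimes\rg(\Gamma)$ by $\Gamma/N$. For $y\in F_\Gamma(D)$, the component $y^{(sN)}=\Phi_N(y\lambda_s^\ast)\lambda_s$ lies in $\fD:=D\otimes\rg(\Gamma)$, since $N\in\cS$. Lemma \ref{Lem:rec} for $\Gamma/N$ gives $y\in\fD$.
\end{proof}

\section{A commutation theorem for induced representations}\label{section:comm}
In this section and the next, we fix a unital inclusion $1\in D\subset A$.

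\begin{Def}
Let $V$ be a $\Gamma$-set. A unital representation $\pi$ of $A\otimes\rg(\Gamma)$ on $\fH$ is \emph{based on $V$} if there are mutually orthogonal projections $(p_v)_{v\in V}$ on $\fH$ with sum $1$, which commute with $\pi(A\otimes1)$ and satisfy $\pi(\lambda_s)p_v\pi(\lambda_s)^\ast=p_{sv}$.
\end{Def}

\begin{Thm}\label{Thm:comm}
Assume that all stabilizers $\Gamma_v$, $v\in V$, belong to $\cS$. If $\pi$ is based on $V$, then
\[\pi(F_\Gamma(D))\subset\pi(D\otimes\rg(\Gamma))''.\]
\end{Thm}
The proof reduces the commutation relation to an interchange of two summations. The interchange is then justified by cutting off the small spectrum of a block of the commuting operator.

\begin{proof}
We omit $\pi$ from the notation. Fix $y\in F_\Gamma(D)$, an operator $T$ commuting with $D\otimes\rg(\Gamma)$, points $v,w\in V$, and vectors $\xi\in p_v\fH$, $\eta\in p_w\fH$. It suffices to prove
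\[\ip{y\xi,T^\ast\eta}=\ip{T\xi,y^\ast\eta}.\]
Put $H:=\Gamma_v$ and $K:=\Gamma_w$. Testing on elementary tensors, one finds
\begin{equation}\label{eq:corner}
p_vxp_v=\Phi_H(x)p_v,\qquad p_wxp_w=\Phi_K(x)p_w\qquad(x\in A\otimes\rg(\Gamma)).
\end{equation}

\emph{Step 1: reduction to one double coset.}
The two inner products are the absolutely convergent sums
\[\sum_{v'\in\Gamma v}\ip{p_{v'}y\xi,T^\ast\eta}\qquad\text{and}\qquad\sum_{w'\in\Gamma w}\ip{p_{w'}T\xi,y^\ast\eta}.\]
The double cosets $KgH$ index both the $K$-orbits $Kgv$ in $\Gamma v$ and the $H$-orbits $Hg^{-1}w$ in $\Gamma w$. It suffices to show that the corresponding partial sums agree. Replacing $(v,\xi,y)$ by $(gv,\lambda_g\xi,y\lambda_g^\ast)$, we may assume $g=e$.

Put $L:=H\cap K$, which is in $\cS$ by Proposition \ref{Prop:perm}. Choose sets of representatives $I\subset K$ for $K/L$ and $J\subset H$ for $L\backslash H$, both containing $e$. Then $i\mapsto iv$ and $j\mapsto j^{-1}w$ enumerate $Kv$ and $Hw$. Since $H,K,L\in\cS$, we have
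\begin{align*}
y_i&:=\Phi_H(\lambda_i^\ast y)\in D\otimes\rg(H),\\
y^j&:=\Phi_K(y\lambda_j^\ast)\in D\otimes\rg(K),\\
y_{ij}&:=\Phi_L(\lambda_i^\ast y\lambda_j^\ast)=\Phi_L(y_i\lambda_j^\ast)=\Phi_L(\lambda_i^\ast y^j)\in D\otimes\rg(L).
\end{align*}
The operator $t:=p_wTp_v$ commutes with $D\otimes\rg(L)$. Put
\[\eta_i:=t^\ast\lambda_i^\ast\eta=\lambda_i^\ast p_{iv}T^\ast\eta,\qquad\xi_j:=t\lambda_j\xi=\lambda_jp_{j^{-1}w}T\xi.\]
By \eqref{eq:corner}, we also have
\[y_i\xi=\lambda_i^\ast p_{iv}y\xi,\qquad(y^j)^\ast\eta=\lambda_jp_{j^{-1}w}y^\ast\eta.\]
All four families are therefore square summable, and the equality to be proved is
\begin{equation}\label{eq:goal}
\sum_{i\in I}\ip{y_i\xi,\eta_i}=\sum_{j\in J}\ip{\xi_j,(y^j)^\ast\eta}.
\end{equation}

\emph{Step 2: the spectral cut-off.}
For $\epsilon>0$, let $q$ and $q'$ be the spectral projections of $|t|$ and $|t^\ast|$ for the interval $(\epsilon,\infty)$. They commute with $D\otimes\rg(L)$, and $tq=q't$. As $\epsilon\to0$, we have $q\eta_i\to\eta_i$ and $q'\xi_j\to\xi_j$, because $\eta_i$ and $\xi_j$ lie in the ranges of $t^\ast$ and $t$. By dominated convergence, \eqref{eq:goal} follows once we show, for every $\epsilon>0$, that
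\begin{equation}\label{eq:goal2}
\sum_{i\in I}\ip{qy_i\xi,\eta_i}=\sum_{j\in J}\ip{\xi_j,q'(y^j)^\ast\eta}.
\end{equation}
The benefit of the cut-off is that
\[\|q\lambda_j\xi\|\leq\epsilon^{-1}\|\xi_j\|,\qquad\|q'\lambda_i^\ast\eta\|\leq\epsilon^{-1}\|\eta_i\|.\]
Hence $(q\lambda_j\xi)_j$ and $(q'\lambda_i^\ast\eta)_i$ are square summable as well.

\emph{Step 3: interchanging the sums.}
For $x\in A\otimes\rg(\Gamma)$, the matrix $[\Phi_L(\lambda_i^\ast x\lambda_j^\ast)]_{i\in I,j\in J}$ has norm at most $\|x\|$. Indeed, it is a corner of the block matrix of $x$ with respect to $\ell^2(\Gamma)=\bigoplus_{gL}\lambda_g\ell^2(L)$. We claim that
\begin{align*}
qx\xi&=\sum_{j\in J}\Phi_L(x\lambda_j^\ast)\,q\lambda_j\xi&&\text{for }x\in D\otimes\rg(H),\\
q'x^\ast\eta&=\sum_{i\in I}\Phi_L(\lambda_i^\ast x)^\ast\,q'\lambda_i^\ast\eta&&\text{for }x\in D\otimes\rg(K).
\end{align*}
By the matrix bound and Step 2, the series converge and depend continuously on $x$. For $x=d\otimes\lambda_{lj}$ with $d\in D$, $l\in L$, $j\in J$, the first formula just says that $q$ commutes with $d\otimes\lambda_l$. The second is checked in the same way on $x=d\otimes\lambda_{il}$. This proves the claim.

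Applying the claim to $y_i$ and $y^j$, we turn the two sides of \eqref{eq:goal2} into
\[\sum_i\sum_j\ip{y_{ij}q\lambda_j\xi,\eta_i}\qquad\text{and}\qquad\sum_j\sum_i\ip{y_{ij}\xi_j,q'\lambda_i^\ast\eta}.\]
Each is the pairing of the bounded matrix $[y_{ij}]$ with two square summable families. So each is the limit of its partial sums over finite rectangles in $I\times J$. Finally, $y_{ij}\in D\otimes\rg(L)$ commutes with $t$ and $q'$, whence
\[\ip{y_{ij}q\lambda_j\xi,\eta_i}=\ip{y_{ij}tq\lambda_j\xi,\lambda_i^\ast\eta}=\ip{y_{ij}q't\lambda_j\xi,\lambda_i^\ast\eta}=\ip{y_{ij}\xi_j,q'\lambda_i^\ast\eta}.\]
The two double series thus have the same terms, and \eqref{eq:goal2} follows.
\end{proof}

\section{Actions on cube complexes: proof of Theorem \ref{Thmint:cube}}\label{section:cube}
Let $V$ be the vertex set of a CAT(0) cube complex of dimension at most $N\geq1$, with the edge-path metric $d$. We identify a cube with its set of vertices, and we count vertices as $0$-dimensional cubes. Put
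\[[x,y]:=\{v\in V:d(x,v)+d(v,y)=d(x,y)\}.\]
We use the following standard facts (see \cite{Che}, \cite{GH}, \cite{BCGNW}). None of them requires local finiteness.
\begin{enumerate}[(a)]
\item Any $x,y,z\in V$ have a unique median $m\in[x,y]\cap[y,z]\cap[z,x]$, and $[x,z]\cap[y,z]=[m,z]$. Every cube has a unique vertex nearest to $z$.
\item For $v\neq x$, the edges at $v$ which lead closer to $x$ span a cube in $[v,x]$, of dimension between $1$ and $N$.
\item An interval $[x,y]$ has at most $(k+1)^N$ vertices at distance $k$ from $x$. In particular it is finite.
\item For $0<r<1$, the kernel $r^{d(x,y)}$ is positive definite.
\end{enumerate}
For (c), Dilworth's theorem divides the hyperplanes separating $x$ and $y$ into $N$ chains. A vertex of $[x,y]$ is determined by the number of hyperplanes in each chain which separate it from $x$.

Fix $o\in V$. For a cube $Q$, let $Q^-$ be its vertex nearest to $o$, and put
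\[U_{Q,k}:=\{x\in V:Q\subset[x,o],\ d(x,Q^-)=k\},\qquad c_k:=2^N(k+1)^N.\]
The next lemma is a base point version of Mizuta's decomposition \cite{Miz}.
\begin{Lem}\label{Lem:Miz}
For each $k$, every $x\in V$ belongs to $U_{Q,k}$ for at most $c_k$ cubes $Q$. Moreover, for $x,y\in V$ and $n\geq0$,
\[\sum_{k+l=n}\sum_Q(-1)^{\dim Q}1_{U_{Q,k}}(x)1_{U_{Q,l}}(y)=\begin{cases}1&\text{if }d(x,y)=n,\\0&\text{otherwise.}\end{cases}\]
\end{Lem}
\begin{proof}
Let $v\in[x,o]$. The cubes $Q\subset[x,o]$ with $Q^-=v$ are exactly those spanned by a set of edges at $v$ leading closer to $x$. By (b), there are at most $2^N$ of them. Together with (c), this gives the first statement.

Let $m$ be the median of $x,y,o$. A cube lies in both $[x,o]$ and $[y,o]$ if and only if it lies in $[m,o]$. Fix $v\in[m,o]$, and let $r$ be the number of edges at $v$ leading closer to $m$. By the first paragraph, the sum of $(-1)^{\dim Q}$ over the cubes $Q\subset[m,o]$ with $Q^-=v$ is $\sum_j\binom rj(-1)^j$. This is $1$ if $v=m$, and $0$ otherwise. So only $v=m$ contributes, and it does so exactly when $d(x,m)+d(m,y)=n$.
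\end{proof}

Now let $\Gamma$ act on the complex, and put $|s|:=d(o,so)$. Let $\varphi_n$ be the characteristic function of $\{s\in\Gamma:|s|=n\}$. Since $|gh^{-1}|=d(g^{-1}o,h^{-1}o)$, Lemma \ref{Lem:Miz} gives Mizuta's estimate
\begin{equation}\label{eq:poly}
\|\varphi_n\|_{\rm cb}\leq(n+1)c_n.
\end{equation}
We write $m_n:=m_{\varphi_n}$. Consider the crossed products
\[\fB:=(A\otimes c_0(V))\rc\Gamma\quad\subset\quad\fE:=(A\otimes\ell^\infty(V))\rc\Gamma,\]
where $\Gamma$ acts trivially on $A$. Then $\fB$ is an ideal of $\fE$, and $A\otimes\rg(\Gamma)\subset\fE$. Let $\chi_k\in\ell^\infty(V)$ be the characteristic function of the sphere of radius $k$ about $o$.

\begin{Lem}\label{Lem:Kh}
Every $x\in A\otimes\rg(\Gamma)$ satisfies
\[\|m_n(x)\|\leq c_n\sum_{k+l=n}\|\chi_kx\chi_l\|_{\fE}.\]
\end{Lem}
\begin{proof}
Let $P_{Q,k}$ be the projection of $\ell^2(\Gamma)$ onto $\ell^2(\{g:g^{-1}o\in U_{Q,k}\})$. By Lemma \ref{Lem:Miz}, we have $\sum_QP_{Q,k}\leq c_k$ and
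\[m_n(x)=\sum_{k+l=n}\sum_Q(-1)^{\dim Q}P_{Q,k}xP_{Q,l},\]
as one sees by comparing matrix entries. By the Cauchy--Schwarz inequality, the inner sum converges weakly and has norm at most
\[\sqrt{c_kc_l}\,\sup_Q\|P_{Q,k}xP_{Q,l}\|.\]
For $v\in V$, let $\Theta_v\colon\fE\to A\otimes\IB(\ell^2(\Gamma))$ be the regular representation associated with evaluation at $v$. It is the identity on $A\otimes\rg(\Gamma)$, and it sends $f\in\ell^\infty(V)$ to multiplication by $g\mapsto f(gv)$. Thus $\Theta_v(\chi_k)$ is the projection associated with $\{g:d(g^{-1}o,v)=k\}$. In particular $P_{Q,k}\leq\Theta_{Q^-}(\chi_k)$, and hence $\|P_{Q,k}xP_{Q,l}\|\leq\|\chi_kx\chi_l\|$.
\end{proof}

The functions $\chi_k$ need not belong to $c_0(V)$. The point of the next proof is that, on elements supported in the sphere of radius $n$, the compressions in Lemma \ref{Lem:Kh} nevertheless fall into $\fB$.

\begin{Prop}\label{Prop:normal}
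Let $f$ be a bounded functional on $A\otimes\rg(\Gamma)$, and let $n\geq0$. Then $f\circ m_n$ is a finite sum of matrix coefficients of a representation based on $V$.
\end{Prop}
\begin{proof}
Let $k+l=n$ and $s\in\Gamma$. In $\fE$ we have
\[\chi_k\lambda_s\chi_l=1_{\Sigma}\lambda_s,\qquad\Sigma:=\{v\in V:d(o,v)=k,\ d(so,v)=l\}.\]
If $|s|=n$, then $\Sigma\subset[o,so]$ is finite. Hence $x\mapsto(\chi_kx\chi_{n-k})_{k=0}^n$ maps
\[Y_n:=\cspan\{a\otimes\lambda_s:a\in A,\ |s|=n\}\]
into $\fB^{n+1}$. As $m_n$ is the identity on $Y_n$, this map is bounded below by Lemma \ref{Lem:Kh}. The Hahn--Banach theorem gives $g_0,\ldots,g_n\in\fB^\ast$ with
\[f(x)=\sum_{k=0}^ng_k(\chi_kx\chi_{n-k})\qquad(x\in Y_n).\]

The multiplier $m_n$ also acts on $\fB$. In the universal representation $\rho$ of $\fB$, we can write $g_k\circ m_n=\ip{\rho(\,\cdot\,)\xi_k,\eta_k}$. Extend $\rho$ to $\fE$. Its restriction to $A\otimes\rg(\Gamma)$ is based on $V$, with $p_v:=\rho(1_{\{v\}})$.

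Let $x=a\otimes\lambda_s$ for an arbitrary $s$, and let $\Sigma$ be as above with $l=n-k$. Taking the limit over finite subsets $F\subset V$, we get
\begin{align*}
\ip{\rho(\chi_kx\chi_{n-k})\xi_k,\eta_k}&=\lim_F\varphi_n(s)\,g_k((a\otimes1_{F\cap\Sigma})\lambda_s)\\
&=g_k(\chi_km_n(x)\chi_{n-k}).
\end{align*}
Indeed both sides vanish if $|s|\neq n$, and $\Sigma$ is finite if $|s|=n$. Summing over $k$, we obtain
\[f(m_n(x))=\sum_{k=0}^n\ip{\rho(x)\rho(\chi_{n-k})\xi_k,\rho(\chi_k)\eta_k}.\]
By linearity and continuity, this holds for all $x\in A\otimes\rg(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thmint:cube}]
Necessity follows from Proposition \ref{Prop:perm}. Assume that all vertex stabilizers are in $\cS$, and let $y\in F_\Gamma(D)$.

Let $f$ be a bounded functional on $A\otimes\rg(\Gamma)$ vanishing on $D\otimes\rg(\Gamma)$. Then $f\circ m_n$ vanishes there too. By Proposition \ref{Prop:normal}, we have $f\circ m_n=\omega\circ\rho$, where $\rho$ is based on $V$ and $\omega$ is a normal functional. Then $\omega$ vanishes on $\rho(D\otimes\rg(\Gamma))''$. This algebra contains $\rho(y)$ by Theorem \ref{Thm:comm}, so $f(m_n(y))=0$. The Hahn--Banach theorem now gives
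\[m_n(y)\in D\otimes\rg(\Gamma)\qquad(n\geq0).\]

For $0<r<1$, put $\psi_r(s):=r^{|s|}$. By \eqref{eq:poly}, the series $m_{\psi_r}(y)=\sum_nr^nm_n(y)$ converges in norm, so its sum lies in $D\otimes\rg(\Gamma)$. By (d), the maps $m_{\psi_r}$ are contractive. Hence they converge pointwise to the identity as $r\to1$, and $y\in D\otimes\rg(\Gamma)$.
\end{proof}

\section{A group without the AP acting freely on a square complex}\label{section:example}
In this section we prove Theorem \ref{Thmint:example}. Following \cite{LS}, we disprove the AP by finding probability measures which escape to infinity but form a Cauchy sequence in $Q(\Gamma)$. Consecutive measures will come from two disjoint expander graphs on a common vertex set. The relations of the group identify the edges of the second graph with those of the first graph at the next level.

\subsection{The graphs}
For $m\geq0$, put $q_m:=2^{m+5}$, and let $X_m$ and $Y_m$ be copies of $\IF_{q_m}^2$. For the moment fix $m$ and write $q:=q_m$. For $c\in\IF_q$, put
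\[R_c:=\{((a,b),(u,v))\in X_m\times Y_m:v=au+b+c\}.\]
These sets are mutually disjoint. Each is the edge set of a $q$-regular bipartite graph with $q^3$ edges. Let $T_c:=q^{-1}1_{R_c}$, regarded as a $q^2\times q^2$ matrix, and let $\Pi$ be the matrix with all entries $q^{-2}$.

\begin{Lem}\label{Lem:exp}
One has $\|T_c-\Pi\|=q^{-1/2}$. In particular the graph $R_c$ is connected.
\end{Lem}
\begin{proof}
Two vertices $(a,b),(a',b')\in X_m$ have $q$ common neighbours if they are equal, one if $a\neq a'$, and none otherwise. Hence $T_cT_c^\ast=\Pi+q^{-1}(1-\Pi')$, where $\Pi'$ is the projection which averages over $b$. As $T_c$ is doubly stochastic, we get $(T_c-\Pi)(T_c-\Pi)^\ast=q^{-1}(1-\Pi')$.
\end{proof}

Put $R_m^-:=R_0$, and let $R_m^+$ be the union of the sets $R_c$ for eight distinct nonzero values of $c$. Then
\[R_m^-\cap R_m^+=\emptyset,\qquad|R_m^+|=8q_m^3=|R_{m+1}^-|.\]
Call two edges \emph{adjacent} if they are distinct and share a vertex.

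\begin{Lem}\label{Lem:pack}
There is a bijection $\theta_m\colon R_m^+\to R_{m+1}^-$ which never sends two adjacent edges to adjacent edges.
\end{Lem}
\begin{proof}
We use the packing theorem of Sauer--Spencer \cite{SS}: if two graphs on $n$ vertices have maximal degrees $d_1,d_2$ with $2d_1d_2<n$, then some bijection of their vertex sets sends no edge to an edge. Apply it to the line graphs of $R_m^+$ and $R_{m+1}^-$. Here $d_1<16q_m$, $d_2<4q_m$ and $n=8q_m^3$, so the hypothesis holds.
\end{proof}

\subsection{The complex}
Define a square complex $Z$ as follows.
\begin{itemize}
\item Its vertices are $o$, $o'$ and $z_m$ for $m\geq0$.
\item Each $x\in X_m$ is an edge from $o$ to $z_m$. Each $y\in Y_m$ is an edge from $o'$ to $z_m$.
\item For each $(x,y)\in R_m^+$, with $(x',y'):=\theta_m(x,y)$, a square is attached along the loop $xy^{-1}y'x'^{-1}$.
\end{itemize}
Put $\Gamma:=\pi_1(Z,o)$.

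\begin{Lem}\label{Lem:CAT}
The universal cover $\widetilde Z$ is a ${\rm CAT}(0)$ square complex.
\end{Lem}
\begin{proof}
By Gromov's link condition and the Cartan--Hadamard theorem (\cite{BH}, Chapters II.4 and II.5), it suffices to show that each link has girth at least $4$. These theorems apply without local finiteness, since there are only finitely many shapes of cells. We check that each link is bipartite and has no multiple edges.

The link of $z_m$ has vertex set $X_m\sqcup Y_m$. Its edge set is $R_m^-\sqcup R_m^+$ for $m\geq1$, and $R_0^+$ for $m=0$. So it has the required properties.

The link of $o$ has vertex set $\bigsqcup_mX_m$, and each square contributes the edge joining $x\in X_m$ to $x'\in X_{m+1}$. It is bipartite by the parity of $m$. A multiple edge would give two edges of $R_m^+$ sharing $x$ whose images under $\theta_m$ share $x'$. This is excluded by Lemma \ref{Lem:pack}. The link of $o'$ is treated in the same way.
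\end{proof}

\subsection{Failure of the AP}
Choose $x_m\in X_m$ for each $m$, and $y_0\in Y_0$. These edges form a spanning tree of the $1$-skeleton of $Z$. Let $\gamma:=x_0y_0^{-1}$, a path from $o$ to $o'$. Then $\Gamma$ is generated by the elements
\[a_x:=[xx_m^{-1}],\qquad b_y:=[\gamma yx_m^{-1}]\qquad(x\in X_m,\ y\in Y_m,\ m\geq0).\]
For $(x,y)\in X_m\times Y_m$, put
\[s(x,y):=a_xb_y^{-1}=[xy^{-1}\gamma^{-1}].\]
The squares give the relations
\begin{equation}\label{eq:rel}
s\circ\theta_m=s\quad\text{on }R_m^+.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thmint:example}]
The group $\Gamma$ acts freely on $\widetilde Z$. It is torsion-free, since $\widetilde Z$ is contractible and finite dimensional.

Let $\Gamma_m$ be the subgroup generated by the $a_x$ and $b_y$ with $x\in X_m$, $y\in Y_m$. We have $a_{x_{m+1}}=e$, and the graph $R_{m+1}^-$ is connected. So $\Gamma_{m+1}$ is generated by $s(R_{m+1}^-)$. By \eqref{eq:rel}, this set equals $s(R_m^+)\subset\Gamma_m$. Thus $\Gamma=\Gamma_0$ is finitely generated.

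Let $\mu_m$ be the image under $s$ of the uniform probability measure on $R_m^-$. By \eqref{eq:rel}, $\mu_{m+1}$ is the image of the uniform probability measure on $R_m^+$. Let $T^-:=T_0$, and let $T^+$ be the average of the eight matrices $T_c$ which make up $R_m^+$. By Lemma \ref{Lem:exp}, we have $\|T^--T^+\|\leq2q_m^{-1/2}$. For a Herz--Schur multiplier $\varphi(gh^{-1})=\ip{\xi_h,\eta_g}$, we obtain
\begin{align*}
|\mu_m(\varphi)-\mu_{m+1}(\varphi)|&=q_m^{-2}\Big|\sum_{x\in X_m,\,y\in Y_m}(T^--T^+)(x,y)\ip{\xi_{b_y},\eta_{a_x}}\Big|\\
&\leq2q_m^{-1/2}\sup_h\|\xi_h\|\sup_g\|\eta_g\|.
\end{align*}
Hence $\|\mu_m-\mu_{m+1}\|_Q\leq2q_m^{-1/2}$. These bounds are summable, so $\mu_m$ converges to some $\mu\in Q(\Gamma)$. Clearly $\mu(1)=1$.

Fix $g\in\Gamma$ and a lift $\tilde o$ of $o$. If $s(x,y)=g$, then the lift of $xy^{-1}$ starting at $\tilde o$ ends at a vertex which depends only on $g$. This lift is a geodesic, because no edge joins $o$ to $o'$. As intervals in $\widetilde Z$ are finite, only finitely many pairs in $\bigsqcup_mX_m\times Y_m$ satisfy $s(x,y)=g$. Therefore $\mu_m(\{g\})=0$ for all large $m$.

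Thus $\mu$ vanishes on all finitely supported functions but not on $1$, and $\Gamma$ fails the AP. By \cite{HK}, $\rg(\Gamma)$ fails the operator approximation property. On the other hand, $\Gamma\in\cS$ by Lemma \ref{Lem:CAT} and Theorem \ref{Thmint:cube}.
\end{proof}

\begin{Rem}
For this group, the analogue of Theorem \ref{Thmint:main} (3) for closed subspaces is false, by \cite{Suz17}, Proposition 3.4. So the use of the bicommutant theorem in Section \ref{section:cube} cannot be replaced by an argument which ignores the \Cs-algebra structure of $D$.
\end{Rem}

\section{General exact groups}\label{section:exact}
For an exact group, property S may be imposed on the intermediate algebra instead of on $\rg(\Gamma)$.

\begin{proof}[Proof of Theorem \ref{Thmint:exact}]
By exactness (\cite{BO}, Theorem 5.1.6), there is a net of unital completely positive Schur multipliers $\theta_i$ on $\IB(\ell^2(\Gamma))$ with two properties. For each $s$, we have $\theta_i(\lambda_s)\to\lambda_s$ in norm. For each $i$, we have $\theta_i(\lambda_s)=0$ outside a finite set $F_i\subset\Gamma$.

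Let $x\in C$, and take $\delta$ and $\Delta$ as in \eqref{eq:Fell} for $\fA=A\rca{\alpha}\Gamma$. By Lemma \ref{Lem:cf},
\[(\id\otimes\theta_i)(\delta(x))=\sum_{s\in F_i}\E_s(x)s\otimes\theta_i(\lambda_s)\in C\otimes\IB(\ell^2(\Gamma)).\]
Passing to the limit gives $\delta(x)\in C\otimes\IB(\ell^2(\Gamma))$. Every functional on $C$ extends to $\fA$, and $\delta(x)\in\fA\otimes\rg(\Gamma)$. So all slices of $\delta(x)$ by functionals on $C$ lie in $\rg(\Gamma)$. Property S of $C$, applied to $\rg(\Gamma)\subset\IB(\ell^2(\Gamma))$, yields $\delta(x)\in C\otimes\rg(\Gamma)$. Applying $\Delta$ and Lemma \ref{Lem:cf}, we get $x\in\cspan\bigcup_s(C\cap As)$. By Lemma \ref{Lem:split}, $C$ splits.
\end{proof}

\begin{Rem}
We have shown that
\[\{\text{groups with the AP}\}\subsetneq\cS\subset\{\text{exact groups}\},\]
and we do not know whether the second inclusion is proper. Theorem \ref{Thmint:cube} gives no information on $\SL(3,\IZ)$, since by property (T) all its actions on finite dimensional CAT(0) cube complexes have a finite orbit of vertices \cite{NR}. By Theorem \ref{Thmint:main}, proving the splitting theorem for this group is the same as proving property S for $\rg(\SL(3,\IZ))$. By Theorem \ref{Thmint:exact}, a counterexample would have to be an intermediate \Cs-algebra which itself fails property S.
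\end{Rem}

\end{document}
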